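\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\newtheorem{proposition}[theorem]{\scshape Proposition}
\newtheorem{corollary}[theorem]{\scshape Corollary}
\theoremstyle{definition}
\newtheorem{remark}{\scshape Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}

\title{The regularity threshold for Euler vortex patch evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
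\maketitle

\noindent{\bf Abstract.} {\small
We determine how rough a 2-D Euler vortex patch may be if its contour, and the velocity on each side of it, are to keep their regularity for all time. For every real $k>2$, an $H^{k-0.5}$ contour remains in that class and the velocity is $H^k$ on each side. For $k=2$ this is false: a $C^1\cap H^{1.5}$ contour with Lipschitz velocity can form a corner in finite time. More precisely, measure the contour by the Fourier weight $|\xi|^{1.5}e^{\phi(\log|\xi|)}$, or its tangent by the modulus of continuity $e^{-\phi(|\log r|)}$. Under a mild condition on $\phi'$, all such patches are globally regular if and only if $\int^\infty\phi(\tau)\tau^{-2}d\tau=\infty$.}

\tableofcontents

\section{Introduction}

\subsection{The incompressible Euler equations}
Smooth vortex patches remain smooth for all time, by the work of Chemin \cite{Ch}, Bertozzi \& Constantin \cite{BC}, and Serfati \cite{Se}. Coutand \& Shkoller \cite{CS} showed that the velocity on each side of the patch boundary then has half a derivative more Sobolev regularity than the boundary. We ask exactly how much initial regularity these statements require.

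The Euler equations on $\R^2$, in vorticity form, are
\begin{equation}\label{euler}
\omega_t+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
For bounded, compactly supported initial vorticity they have a unique global solution \cite{Yu,MB}. Its velocity is bounded and log-Lipschitz, and the flow $\eta(\cdot,t)$ is an area-preserving homeomorphism of the plane.

\subsection{The 2-D vortex patch problem}
We identify $\R^2$ with $\C$ and $\Sone$ with $\R/2\pi\mathbb Z$. A \emph{contour} is a counterclockwise curve $z\in C^1(\Sone;\C)$ such that
\[
|z|_*=\inf_{\alpha\ne\beta}\frac{|z(\alpha)-z(\beta)|}{|\alpha-\beta|}>0,
\]
where $|\alpha-\beta|$ is the distance in $\Sone$. Its image is $\Gamma$, its interior is $\Omega^+$, and its exterior is $\Omega^-$. The velocity $u=K*{\bf 1}_{\Omega^+}$ has restrictions $u^\pm$ to $\Omega^\pm$, and by Green's formula
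\begin{equation}\label{BS}
\overline{u(x)}=\frac1{2\pi i}\int_{\Omega^+}\frac{dy_1dy_2}{x-y}=\frac1{4\pi}\oint_\Gamma\frac{\bar y-\bar x}{y-x}\,dy .
\end{equation}
The vortex patch with initial contour $z_0$ is the solution $\omega={\bf 1}_{\Omega^+(t)}$ of (\ref{euler}). Its boundary $\Gamma(t)$ is parameterized by $z(\alpha,t)=\eta(z_0(\alpha),t)$.

The 2-D theorem of \cite{CS} starts from the global bound
\begin{equation}\label{bounds}
\frac1{|z|_*(t)}+\|z(\cdot,t)\|_{H^{k-0.5}(\Sone)}+\|\nabla u(\cdot,t)\|_{L^\infty}\le F(t)<\infty ,
\end{equation}
and concludes that $u^\pm(\cdot,t)$ is $H^k$ up to $\Gamma(t)$. It is proved for integers $k\ge4$, and a remark there extends it to $k=3$.

At a fixed time, the passage from the contour to the velocity is a question about the Beurling transform of ${\bf 1}_{\Omega^+}$. It was settled by Cruz \& Tolsa \cite{CT} for $1.5<k\le2$ and by Prats \cite{Pr} for higher integers $k$. For the evolution, Kiselev \& Luo \cite{KLu} proved global well-posedness for $W^{2,p}$ contours, $1<p<\infty$, and ill-posedness in $C^2$.

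Much less is known below the H\"older classes $C^{1,\gamma}$. Lee \cite{Le} proved that contours remain $C^1$ for a short time when the tangent has a modulus of continuity such as $|\log r|^{-\beta}$, $\beta>3$, and left global regularity open. Patches that start with a corner were studied numerically by Cohen \& Danchin \cite{CD}, and rigorously by Elgindi \& Jeong \cite{EJ} and Elgindi \& Jo \cite{EJo}. The last paper proves that acute corners cusp instantly.

\subsection{Statement of the main result}
Let $\phi:[0,\infty)\to[0,\infty)$ be nondecreasing, and write $\jb\xi=1+|\xi|$. On $\R^2$ or $\Sone$ we set
\[
\|f\|_{H^{s,\phi}}=\big\|\jb\xi^s e^{\phi(\log\jb\xi)}\hat f(\xi)\big\|_{L^2},
\]
and on a domain $H^{s,\phi}$ is the space of restrictions. We also set
\[
\mu_\phi(r)=e^{-\phi(\log_+(1/r))},\qquad
\|z\|_{C^{1,\phi}}=\|z\|_{C^1}+\sup_{\alpha\ne\beta}\frac{|z'(\alpha)-z'(\beta)|}{\mu_\phi(|\alpha-\beta|)} .
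\]
The choice $\phi(\tau)=\gamma\tau$ gives $H^{s+\gamma}$ and, for $0<\gamma<1$, the usual $C^{1,\gamma}$. We call $\phi$ a \emph{regular weight} if it is $C^1$, $\phi(0)=0$, $\phi'$ is positive and bounded, and $\sqrt\tau\,\phi'(\tau)\to\infty$ as $\tau\to\infty$. The deciding condition is
\begin{equation}\label{osgood}
\int_1^\infty\frac{\phi(\tau)}{\tau^2}\,d\tau=\infty .
\end{equation}

\begin{theorem}[Global regularity]\label{thm1}
Let $\phi$ be a regular weight satisfying {\rm(\ref{osgood})}, let $z_0$ be a contour, and let $T,R<\infty$.
\begin{enumerate}
\item[\rm(a)] If $z_0\in C^{1,\phi}$, then for some $a>0$ depending only on $\phi$,
\[
\sup_{0\le t\le T}\Big(\frac1{|z|_*(t)}+\|z(\cdot,t)\|_{C^{1,a\phi}}+\|\nabla u(\cdot,t)\|_{L^\infty}\Big)<\infty .
\]
\item[\rm(b)] If $z_0\in H^{1.5,\phi}$, then the conclusion of {\rm(a)} holds, and
\[
\sup_{0\le t\le T}\Big(\|z(\cdot,t)\|_{H^{1.5,\phi}}+\|u^+(\cdot,t)\|_{H^{2,\phi}(\Omega^+(t))}+\|u^-(\cdot,t)\|_{H^{2,\phi}(\Omega^-(t)\cap B(0,R))}\Big)<\infty .
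\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Corner formation]\label{thm2}
Let $\phi$ be any nondecreasing function for which {\rm(\ref{osgood})} fails. There are a time $T>0$ and a vortex patch with the following properties.
\begin{enumerate}
\item[\rm(a)] For $0\le t<T$, the constant-speed parameterization of $\Gamma(t)$ is a contour in $H^{1.5,\phi}\cap C^{1,\phi}$, the velocity is Lipschitz, and $u^\pm(\cdot,t)\in H^{2,\phi}(\Omega^\pm(t)\cap B(0,R))$ for every $R$. The norms are bounded on compact subsets of $[0,T)$.
\item[\rm(b)] $\Gamma(T)$ has a corner at a point $x_*$. Near $x_*$ it consists of two Lipschitz arcs whose tangents stay within an angle $1/30$ of two perpendicular directions.
\item[\rm(c)] $\int_0^T\|\nabla u(\cdot,t)\|_{L^\infty}dt=\infty$. Near $x_*$, neither $u^+(\cdot,T)$ nor $u^-(\cdot,T)$ is Lipschitz or of class $H^2$.
\end{enumerate}
\end{theorem}

Taking $\phi(\tau)=(k-2)\tau$ in Theorem \ref{thm1} and $\phi=0$ in Theorem \ref{thm2} gives the exact range of exponents.

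\begin{corollary}
For every real $k>2$ and every contour $z_0\in H^{k-0.5}$, the bound {\rm(\ref{bounds})} holds, and $u^\pm(\cdot,t)\in H^k(\Omega^\pm(t)\cap B(0,R))$ for all $t$ and $R$. For every $k\le2$, {\rm(\ref{bounds})} can hold initially and fail in finite time. For $k=2$ the $H^k$ regularity of $u^+$ and $u^-$ can be lost as well.
\end{corollary}

\begin{remark}
All patches whose tangent has modulus of continuity $\exp(-|\log r|/(\log|\log r|)^p)$, for small $r$, are globally regular when $p\le1$, and some form a corner when $p>1$. In particular, no modulus $|\log r|^{-\beta}$ suffices, so the local solutions of \cite{Le} need not be global. By contrast, Dini continuity of the \emph{vorticity} persists for all time \cite{Ko}.
\end{remark}

\begin{remark}
The growth condition on $\phi'$ excludes only oscillating weights. If $\sqrt\tau\,\phi'(\tau)$ has a finite limit, then (\ref{osgood}) fails and Theorem \ref{thm2} applies.
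\end{remark}

\begin{remark}
Here is the origin of (\ref{osgood}). A contour that looks like a right angle at the scales $e^{-L}<r<1$ creates a strain of size $L$. This strain amplifies an angular defect $e^{-\phi(\tau)}$ at scale $e^{-\tau}$ at an exponential rate comparable to $L$. The corner therefore advances according to $\frac d{dt}\phi(L)\approx L$, and reaches $L=\infty$ in finite time exactly when (\ref{osgood}) fails.

The hyperbolic flow at a right angle goes back to Bahouri \& Chemin \cite{BaCh} and Kiselev \& \v Sver\'ak \cite{KS}. For patches it was exploited by Kiselev \& Li \cite{KLi}, with a solid boundary, and by Denisov \cite{De}, with an external flow. We have a single patch with no boundary, force or symmetry, and one side of the corner is unstable. Controlling that side is the main new step.
\end{remark}

\begin{remark}
We do not treat the 3-D theorem of \cite{CS}. Nor do we decide whether the $H^k$ regularity of $u^\pm$, taken by itself, can be lost when $k<2$.
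\end{remark}

\noindent{\bf Notation.} The letters $C$ and $c$ denote positive constants that may change from line to line. We write $P_j$ for the Fourier multiplier on $\Sone$ with symbol $\chi_0(2^{-j}\xi)$, where $\chi_0$ is real, smooth, even, supported in $[-1,1]$, and equal to $1$ on $[-\frac12,\frac12]$.

\subsection{Outline of the paper}
Section \ref{sec2} bounds $\nabla u$ in terms of the contour. Theorem \ref{thm1} is proved in Section \ref{sec3}. Theorem \ref{thm2} is proved in Section \ref{sec4} by a fixed-point procedure. Both proofs use a Sobolev estimate for a fixed contour, Proposition \ref{tame}, which is proved independently in Section \ref{sec5}. The appendix contains two elementary lemmas on weights.

\section{A bound for the velocity gradient}\label{sec2}
For a contour $z$ we define
\[
A=1+\sup_{x\in\R^2,\ r>0}\Big|\int_{\Omega^+\setminus B(x,r)}\nabla K(x-y)\,dy\Big| ,
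\]
so that $\|\nabla u\|_{L^\infty}\le CA$. The following is the geometric lemma of \cite{BC}, adapted to the modulus $\mu_\phi$.

\begin{lemma}\label{geom}
Let $\phi$ be a regular weight and suppose that $1/|z|_*+\|z\|_{C^{1,\phi}}\le M$, with $M\ge2$. Then
\[
A\le C\big(1+|\Omega^+|+\phi^{-1}(C\log M)\big),
\]
where $C$ depends only on $\phi$.
\end{lemma}

\begin{proof}
The kernel $\nabla K$ is even and has mean zero on circles, so it has mean zero on half-circles.

First let $x\in\Gamma$, with outward unit normal $n$. Since $\phi$ is Lipschitz, $\mu_\phi(Mr)\le M^C\mu_\phi(r)$. Taylor's formula then gives
\begin{equation}\label{cusp}
|(y-x)\cdot n|\le M_1|y-x|\,\mu_\phi(|y-x|)\quad\text{for all }y\in\Gamma,\qquad M_1=M^C.
\end{equation}
Let $\rho=e^{-\tau}$, where $\phi(\tau)=2\log(2M_1)$. The points of $B(x,\rho)$ that violate (\ref{cusp}) form two connected sets, each containing a normal segment issuing from $x$. One of them therefore lies in $\Omega^+$ and the other in $\Omega^-$. Hence, on a circle of radius $r<\rho$ about $x$, the set $\Omega^+$ differs from a half-circle by an angle at most $CM_1\mu_\phi(r)$.

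The radii below $\rho$ thus contribute at most
\[
CM_1\int_\tau^\infty e^{-\phi}\le CM_1e^{-\phi(\tau)/2}\le C.
\]
The radii in $[\rho,1]$ contribute at most $C\tau$, and the remaining ones at most $C|\Omega^+|$.

Now let $x'$ be arbitrary, and let $x\in\Gamma$ be a nearest point, at distance $d$. Circles about $x'$ of radius less than $d$ contribute nothing, so we may take $r\ge d$. Moving the center from $x'$ to $x$ then changes the integral by at most $C+Cd\int_r^\infty\varrho^{-2}d\varrho\le C$.
\end{proof}

\section{Global regularity of the contour and the velocity: Proof of Theorem \ref{thm1}}\label{sec3}
In Steps 1--3 we assume that $z_0$ is smooth. Then $z(\cdot,t)$ is a smooth contour for all time and $u^\pm$ is smooth up to $\Gamma(t)$ (see \cite{Ch,BC} and \cite[Chapter 8]{MB}). The constants depend only on $\phi$, $T$, $|z_0|_*$, and the norm of $z_0$ in the hypothesis. We set
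\[
a_0=\min\Big\{1,\frac1{2\|\phi'\|_{L^\infty}}\Big\},\qquad\delta=\frac{a_0}{2T},\qquad a(t)=a_0-\delta t,\qquad I(t)=\int_0^tA(t')\,dt'.
\]

\step{Step 1. A tangent vector field.}
We follow \cite{BC}, but let the modulus of continuity weaken with time. By (\ref{cusp}) for the weight $a_0\phi$, the data $\varphi=0$, $\nabla^\perp\varphi=z_0'$ on $\Gamma(0)$ form a Whitney jet with modulus $\mu_{a_0\phi}$. Whitney's extension operator \cite[VI.2.3, VI.4.6]{St} gives a compactly supported $\varphi$ whose gradient has this modulus, with a controlled constant. Since $z_0$ is smooth, $\nabla\varphi$ is also Lipschitz.

Define $W(\eta(x,t),t)=\nabla\eta(x,t)\nabla^\perp\varphi(x)$. This field is divergence free, and
\[
W_t+u\cdot\nabla W=\nabla u\,W,\qquad W(z(\alpha,t),t)=\partial_\alpha z(\alpha,t).
\]
It is $C^{1/2}$ on each side of $\Gamma(t)$ and continuous across it. Therefore
\[
Y(t)=\sup_{x\ne x'}\frac{|W(x,t)-W(x',t)|}{\mu_{a(t)\phi}(|x-x'|)}
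\]
is bounded on $[0,T]$. Also $\|W\|_{L^\infty}\le Y$, because $W$ has compact support.

Since $\operatorname{div}({\bf 1}_{\Omega^+}W)=0$, we have the commutator identity of \cite{BC}: off $\Gamma(t)$,
\[
G(x):=\nabla u(x)W(x)=\int_{\Omega^+}\nabla K(x-y)\big(W(x)-W(y)\big)\,dy .
\]
Let $r=|x-x'|\le1$ and $\mu=\mu_{a(t)\phi}$. Inside $B(x,2r)$ we bound the integrals for $G(x)$ and $G(x')$ separately. Outside it we write the difference of the integrands as
\[
\nabla K(x-y)\big(W(x)-W(x')\big)+\big(\nabla K(x-y)-\nabla K(x'-y)\big)\big(W(x')-W(y)\big).
\]
This gives
\[
|G(x)-G(x')|\le CY\Big(\int_0^{3r}\frac{\mu(\varrho)}\varrho\,d\varrho+A\mu(r)+r\int_r^\infty\frac{\mu(\varrho)}{\varrho^2}\,d\varrho\Big).
\]
By Lemma \ref{weights}, with $\tau=\log_+(1/r)$,
\begin{equation}\label{comm}
|G(x)-G(x')|\le\Big(\frac\delta2\phi(\tau)+C_1A\Big)Y\mu(r).
\end{equation}
This also holds for $r\ge1$, since $|G|\le CAY$.

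\step{Step 2. The Lipschitz bound.}
Follow two particles off $\Gamma(t)$, at distance $r(t)$, and let $y(t)$ be the quotient in the definition of $Y(t)$. We have $|\dot r|\le CAr$. After enlarging $C_1$, (\ref{comm}) gives
\[
\dot y\le\big(-\delta\phi(\tau)+C_1A\big)y+\Big(\frac\delta2\phi(\tau)+C_1A\Big)Y .
\]
Set $\tilde y=e^{-3C_1I}y$ and $\tilde Y=\sup_{[0,T]}e^{-3C_1I}Y$. Then
\[
\frac{d\tilde y}{dt}\le\big(\delta\phi(\tau)+2C_1A\big)\big(\tilde Y/2-\tilde y\big),
\]
so $\tilde y\le\max\{Y(0),\tilde Y/2\}$. As $\tilde Y$ is finite, it follows that $\tilde Y\le Y(0)$.

The flow is bi-Lipschitz with constant $e^{CI}$. Hence
\[
1/|z|_*(t)+\|z(\cdot,t)\|_{C^{1,a_0\phi/2}}\le Ce^{CI(t)} ,
\]
and Lemma \ref{geom} yields $\dot I=A\le C\big(1+\phi^{-1}(C(1+I))\big)$. By (\ref{osgood}),
\[
\int_0^\infty\frac{dy}{1+\phi^{-1}(y)}=\int_0^\infty\frac{\phi'(\tau)}{1+\tau}\,d\tau\ge\int_0^\infty\frac{\phi(\tau)}{(1+\tau)^2}\,d\tau=\infty .
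\]
Thus $I(T)\le C$, and the bound in (a) follows with $a=a_0/2$.

\step{Step 3. Sobolev regularity.}
By Lemma \ref{weights}, $H^{1.5,\phi}\subset C^{1,a_0\phi/2}$. The weight $a_0\phi/2$ is regular and satisfies (\ref{osgood}), so Step 2 applies to it. Proposition \ref{tame} then gives
\[
\|\partial_tz\|_{H^{1.5,\phi}}=\|u\circ z\|_{H^{1.5,\phi}}\le C\big(1+\|z\|_{H^{1.5,\phi}}\big)\quad\text{on }[0,T],
\]
and Gronwall's inequality bounds $\|z\|_{H^{1.5,\phi}}$.

\step{Step 4. General data.}
For large $j$, the smooth contours $P_jz_0$ satisfy the hypotheses uniformly. By the preceding bounds, a subsequence of the corresponding solutions converges in $C([0,T];C^1(\Sone))$ to a family of contours $z$ that obeys the same bounds. The velocities converge uniformly, so $\partial_tz=u\circ z$. By uniqueness, $z$ is the vortex patch with initial contour $z_0$. Lemma \ref{geom} and Proposition \ref{tame} now bound $\nabla u$ and $u^\pm$. \qed

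\section{Corner formation: Proof of Theorem \ref{thm2}}\label{sec4}
We construct the solution with time reversed, so that it has a corner at $t=0$ and is regular for $0<t\le T$.

One side of the corner lies along the expanding direction of the flow and is stable. The other lies along the contracting direction, and tends to fall away until it continues the first side in a straight line. We need it to fall at the scale $e^{-s}$ at a prescribed time $t_0(s)$. As in the Lyapunov--Perron construction of stable manifolds, we therefore prescribe the unstable side at that time and solve for it in both time directions.

\subsection{Choice of parameters}
Fix $\varrho\in C_c^\infty(0,\infty)$ with $\varrho\ge0$ and $\varrho\ge3200$ on $[1,4]$. Set
\[
\psi(\tau)=\jb\tau^{-1/8}+\int_0^\infty\varrho\Big(\frac\sigma{\jb\tau}\Big)\frac{\phi(\sigma)}{\sigma^2}\,d\sigma,\qquad\Phi(\tau)=\int_0^\tau\psi .
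\]
Since (\ref{osgood}) fails, $\psi$ and $\psi'$ tend to zero, and $\int_1^\infty\psi(\tau)\,d\tau/\tau<\infty$ by Fubini's theorem. In particular $\Phi$ is a regular weight. For $\tau\ge1$ we have $\psi\ge1600\,\phi(\tau)/\jb\tau$ on $[\tau/2,\tau]$. Hence
\begin{equation}\label{major}
\phi(\tau)\le m\Phi(\tau)/4\quad\text{for }\tau\ge1,\qquad\text{where }m=1/100 .
\end{equation}

We shall fix a small $\eps\le m$ and then a large $N$. Until Section \ref{final}, the constants $C$, $c$, $\Lambda$ are independent of $\phi$, $\eps$, $N$, while $C_\eps$ may depend on $\eps$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$, $\chi>0$ on $(0,\infty)$, and $\chi=1$ on $[1,\infty)$. Define
\[
\psi_N(\tau)=\chi(\tau-N)\psi(\tau),\qquad T=\int_N^\infty\frac{\psi_N(\tau)}\tau\,d\tau,
\]
and, for $s\in\R$,
\[
t_0(s)=\chi(s)\int_{\max\{s,N\}}^\infty\frac{\psi_N(\tau)}\tau\,d\tau,\qquad h_0(s)=\frac\pi4\,\chi\Big(1+\frac{s-N}{\sqrt N}\Big).
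\]
Thus $t_0=0$ for $s\le0$, $t_0=T$ on $[1,N]$, and $t_0$ decreases to $0$ on $[N,\infty)$. There is $\nu=\nu(N)$, tending to $0$ as $N\to\infty$, such that
\begin{equation}\label{nu}
T+\psi_N+|h_0'|+|h_0''|+\jb s\big(|t_0'|+|t_0''|\big)\le\nu .
\end{equation}

Let $L(t)\in[N,\infty]$ be the inverse of $t_0$ on $[N,\infty)$, with $L(0)=\infty$. Set
\[
\lambda(s,t)=1+\min\{|s|,L(t)\},\qquad w(s,t)=\exp\Big(-m\int_{\min\{|s|,L(t)\}}^{|s|}\psi_N(\tau)\,d\tau\Big).
\]
Then $w=1$ for $|s|\le L(t)$, and in particular on the curve $\Sigma=\{t=t_0(s)\}$. For $|s|>L(t)$ we have $\partial_t\log w=-mL$. Everywhere $|\partial_s\log w|\le m\nu$.

For large $N$ we also have the implication
\begin{equation}\label{gap}
s_*\ge N-\sqrt N,\quad|s-s_*|\le s^{1/3},\quad s+3\sqrt s\le L(t)\quad\Longrightarrow\quad t_0(s_*)-t\ge s^{-2/3}.
\end{equation}
Indeed, $s+2\sqrt s\ge\max\{s_*,N+1\}$, so that $t_0(s_*)-t\ge\int_{s+2\sqrt s}^{s+3\sqrt s}\psi(\tau)\,d\tau/\tau\ge cs^{-5/8}$.

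\subsection{The functional framework}
Fix a smooth unit-speed curve $\ell:\R\to\C$ that bounds a convex half-strip, with
\[
\ell(s)=s\quad\text{for }s\le-2,\qquad\ell(s)=-s+i\pi/2\quad\text{for }s\ge2 .
\]
Write $\ell''=i\kappa\ell'$. To a real function $h(s,t)$ we associate
\[
\zeta=\ell-i\ell'h,\qquad Z=e^\zeta,\qquad q=\bar Z/Z=e^{-2i\im\zeta}.
\]
For $\tau\ge2$ we have $Z(-\tau,t)=e^{-\tau-ih(-\tau,t)}$ and $Z(\tau,t)=ie^{-\tau+ih(\tau,t)}$. So $h=0$ describes a drop with a right-angled corner at the origin, and the opening angle at scale $e^{-\tau}$ is $\pi/2+h(\tau,t)+h(-\tau,t)$.

Let $I_s=[s-1,s+1]$, and let
\[
b(\tau)=m\big(2-\jb\tau^{-1/4}\big)\in[m,2m).
\]
We define $\HH$ as the set of continuous $h:\R\times[0,T]\to[-2m,\pi/2+2m]$ such that:
\begin{enumerate}
\item[(H1)] $|h(0,t)|\le\eps$, $\ \|h_s(\cdot,t)\|_{C^{3/4}(I_s)}\le\eps w(s,t)$, and $|h(s,t)-h(s,t')|\le\eps^{-1}\jb s|t-t'|$;
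\item[(H2)] $|h(s,t)|\le b(|s|)$ if $s\le0$, and also if $s\ge0$ and $s+3\sqrt s\le L(t)$;
\item[(H3)] $|\pi/2-h(s,t)-h(-s,t)|\le w(s,t)$ if $s\ge L(t)$.
\end{enumerate}
The curve is thus close to a right angle well above the scale $e^{-L(t)}$, and becomes flat below it.

The set $\HH$ is convex, and it is compact for locally uniform convergence. It is nonempty, because it contains
\[
h(s,t)=2h_0(s)\,\chi\big(1+s(t-t_0(s))\big).
\]
Indeed, this function vanishes for $s\le N-\sqrt N$ and equals $\pi/2$ for $s\ge L(t)$. Its first two $s$-derivatives are $O(\nu)$ by (\ref{nu}), and (H2) follows from (\ref{gap}) with $s_*=s$.

Let $h\in\HH$, with $\eps$ small. Together with the origin, $Z(\cdot,t)$ is a counterclockwise Jordan curve, and
\begin{equation}\label{chord}
|Z|\approx|Z_s|\approx e^{-|s|},\qquad|Z(s,t)-Z(s',t)|\ge c\min\{1,|s-s'|\}\big(e^{-|s|}+e^{-|s'|}\big).
\end{equation}
Let $\Omega(t)$ be its interior and $u=K*{\bf 1}_{\Omega(t)}$. We define the \emph{strain} $S(s,t)\in\C$ by
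\begin{equation}\label{defS}
u(Z(s,t),t)-u(0,t)=S(s,t)\,\overline{Z(s,t)} .
\end{equation}

\subsection{Estimates for the strain}
Part (a) of the next lemma is a contour version of the expansions in \cite{KS,EJ}.

\begin{lemma}\label{strain}
The function $S$ depends continuously on $h\in\HH$, for locally uniform convergence. Moreover:
\begin{enumerate}
\item[\rm(a)] $\displaystyle S(s,t)=\frac1{4\pi}\int_0^{|s|}\big(e^{-2ih(-\tau,t)}+e^{2ih(\tau,t)}\big)\,d\tau+O(1)$;
\item[\rm(b)] $\|S_s(\cdot,t)\|_{C^{3/4}(I_s)}+|S(s,t)-S(-s,t)|\le Cw(s,t)$;
\item[\rm(c)] $|S(s,t)-S(s,t')|\le C_\eps\jb s\,\delta^{3/4}$ whenever $\delta=\jb s|t-t'|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h_n\to h$, the indicator functions of the domains converge in $L^1$, uniformly in $t$. The velocities then converge uniformly, which proves the continuity.

We omit $t$ where possible. Put $Q(x)=\overline{(u(x)-u(0))}/x$, so that $\bar S=Q\circ Z$. By (\ref{BS}),
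\begin{equation}\label{Q}
Q(x)=\frac1{2\pi i}\int_\Omega\frac{dy_1dy_2}{y(x-y)},\qquad
Q(x)=\frac1{4\pi}\int_\R\frac{q(s')-q(s)}{Z(s')-x}\,Z_s(s')\,ds' .
\end{equation}
The second formula holds, for any $s$, when $x\notin\overline\Omega$ and when $x=Z(s)$.

\step{Proof of (a).}
Take $x=Z(s)$. The last integrand in (\ref{Q}) is bounded for $|s'-s|\le1$. Elsewhere, by (\ref{chord}),
\[
\frac{Z_s(s')}{Z(s')-x}=\zeta_s(s'){\bf 1}_{|s'|<|s|}+O\big(e^{-||s'|-|s||}\big).
\]
The integrals of $\zeta_s$ and of $q\im\zeta_s$ over $[-|s|,|s|]$ are bounded, since $\zeta(|s|)-\zeta(-|s|)$ is bounded and $q\im\zeta_s=\frac i2q_s$. What remains is
\[
4\pi Q(x)=\int_{-|s|}^{|s|}q\re\zeta_s\,ds'+O(1)=\int_0^{|s|}\big(q(-\tau)-q(\tau)\big)\,d\tau+O(1).
\]
For $\tau\ge2$ we have $q(-\tau)=e^{2ih(-\tau)}$ and $q(\tau)=-e^{-2ih(\tau)}$. Taking conjugates gives (a).

\step{Proof of (b).}
By (H3), $|q(s)-q(-s)|\le2w(s)$. Together with (H1) and the slow variation of $w$, this gives
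\[
|q(s')-q(s)|\le Cw(s)\,e^{||s'|-|s||/2}.
\]
Split the density $q-q(s)$ in (\ref{Q}) by a smooth cut-off that equals $1$ where $||s'|-|s||\le2$ and vanishes where $||s'|-|s||\ge4$. Write $Q=Q_1+Q_2$ accordingly.

After dilation by $e^{|s|}$, the near part $Q_1$ is a Cauchy integral over at most two uniformly $C^{1,3/4}$ arcs. Its density is compactly supported and has $C^{1,3/4}$ norm at most $Cw(s)$. By the Plemelj--Privalov theorem \cite[Chapter 2]{Mu}, the one-sided boundary values of the Cauchy integral of a compactly supported $C^{3/4}$ density are $C^{3/4}$, with comparable norm. Applying this before and after an integration by parts, we get $\|Q_1\circ Z\|_{C^{1,3/4}(I_{\pm s})}\le Cw(s)$.

The far part $Q_2$ is holomorphic near $Z(I_{\pm s})$. For $x$ in this set, (\ref{chord}) gives
\[
|Q_2(x)-Q_2(Z(s))|+|xQ_2'(x)|+|x^2Q_2''(x)|\le C\int_\R e^{-||s'|-|s||}\,|q(s')-q(s)|\,ds'\le Cw(s).
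\]
This proves (b).

\step{Proof of (c).}
First fix $x=Z(s,t)$ and vary the domain in the area integral of (\ref{Q}). The set $\Omega(t)\triangle\Omega(t')$ is covered by the points $y=\exp(\ell(s')-i\ell'(s')v)$ with $v$ between $h(s',t)$ and $h(s',t')$. For each $s'$, the range of $v$ has length at most $\eps^{-1}\delta\jb{s'}/\jb s$.

In the variables $(s',v)$, the integrand including the Jacobian is at most $C|y|/|x-y|$. This is bounded by
\[
C\min\{1,e^{|s|-|s'|}\}\quad\text{if }|s'-s|\ge1,\qquad C|s'-s|^{-3/4}|v-h(s,t)|^{-1/4}\quad\text{otherwise}.
\]
Hence $Q(x)$ changes by at most $C_\eps\jb s\delta^{3/4}$.

Next move the point. We have $|Z(s,t)-Z(s,t')|\le C_\eps\delta|x|$. Since $u$ is log-Lipschitz and $|Q|\le C\jb s$ at these points, $Q$ again changes by at most $C_\eps\jb s\delta^{3/4}$.
\end{proof}

Because $b$ increases, the strain points strictly inside the cone allowed by (H2), with a margin that absorbs all errors.

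\begin{lemma}\label{cone}
We have $|S|\le C\lambda$. There is a constant $\Lambda\ge2$ such that, if $N\ge\Lambda$ and $|s|\ge\Lambda$, then
\[
|S|\ge\lambda/10,\qquad\vartheta:=\arg S\ \text{ satisfies }\ |\vartheta|\le2b(|s|)-c\lambda^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $a=\lambda-1$, and consider the integral in Lemma \ref{strain}(a). By (H3), the range $\tau\ge L$ contributes at most $\int_L^\infty w\,d\tau\le CL^{1/8}$; here we use $\psi\ge\jb\tau^{-1/8}$. The range $L-3\sqrt L\le\tau\le L$ contributes $O(\sqrt L)$. Neither range is met unless $a\ge L/2$. For all other $\tau$, (H2) applies at both $\pm\tau$. Therefore
\[
S=\frac1{4\pi}\int_0^a\big(e^{2i\beta_1(\tau)}+e^{2i\beta_2(\tau)}\big)\,d\tau+O(\sqrt\lambda),\qquad|\beta_j(\tau)|\le b(\tau).
\]
This gives $|S|\le C\lambda$, and $\re S\ge\lambda/10$ for large $\lambda$. It also gives
\[
|S|\sin\big(2b(a)\pm\vartheta\big)\ge\frac1{2\pi}\int_0^a\sin\big(2b(a)-2b(\tau)\big)\,d\tau-C\sqrt\lambda\ge c\lambda^{3/4}
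\]
for large $\lambda$, because $\int_0^a(b(a)-b(\tau))\,d\tau\ge m(\lambda^{3/4}-4)/3$. Finally, $b(a)\le b(|s|)$.
\end{proof}

\subsection{The fixed-point procedure}
Given $h\in\HH$, define
\[
F(s,t,y)=\frac{S(s,t)}{\ell'(s)}\,e^{-2i\im(\ell(s)-i\ell'(s)y)},\qquad f=-\im F,\qquad V(s,t)=\frac{\re F(s,t,h(s,t))}{1+\kappa(s)h(s,t)} .
\]
We have $\zeta_t=-i\ell'h_t$ and $\zeta_s=\ell'(1+\kappa h-ih_s)$. By (\ref{defS}), it follows that
\begin{equation}\label{equiv}
Z_t+VZ_s=u(Z,t)-u(0,t)\quad\Longleftrightarrow\quad h_t+Vh_s=f(s,t,h).
\end{equation}
We let $g=\Theta(h)$ be the solution of
\begin{equation}\label{geq}
g_t+Vg_s=f(s,t,g)\quad\text{in }\R\times[0,T],\qquad g=h_0\quad\text{on }\Sigma .
\end{equation}

For $|s|\ge\Lambda$ the right side is
\begin{equation}\label{fform}
f=-|S|\sin(2y+\vartheta)\quad\text{if }s\le-\Lambda,\qquad f=|S|\sin(2y-\vartheta)\quad\text{if }s\ge\Lambda .
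\end{equation}
Lemmas \ref{strain} and \ref{cone} give, with norms taken over $I_s$ or $I_s\times[-2,2]$,
\begin{equation}\label{coef}
|V|+|f|+\|f_y\|_{C^1}\le C\lambda,\qquad\|V_s\|_{C^{3/4}}\le C(1+\eps\lambda),\qquad\|f_s\|_{C^{3/4}}\le Cw .
\end{equation}
The functions $V_s$ and $f_s$ are jointly continuous, by interpolation.

The characteristics $\dot X=V(X,t)$ exist on $[0,T]$. For large $N$, along each of them $\jb X$ varies by at most a factor $2$, and by (\ref{nu}),
\begin{equation}\label{trans}
\frac12\le\frac d{dt}\big(t-t_0(X)\big)\le\frac32,\qquad\Big|\frac d{dt}\log w\Big|\le2m\lambda .
\end{equation}
Each characteristic therefore meets $\Sigma$ at exactly one point $(s_*,t_*)$, and (\ref{geq}) has a unique $C^1$ solution. If $h_n\to h$ in $\HH$, the coefficients converge locally uniformly, with uniform Lipschitz bounds in $(s,y)$. The characteristics and the solutions then converge as well, so $\Theta$ is continuous.

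We now show that $g\in\HH$. A dot denotes the derivative along a characteristic.

\step{Step 1. The range of $g$, and (H2).}
Along any characteristic, $|\dot b|\le C\lambda\jb X^{-5/4}\le C$, where $b=b(|X|)$. We enlarge $\Lambda$ so that the terms $c\lambda^{3/4}$ below dominate this constant. There are three kinds of characteristics.

On one that meets $|s|\le\Lambda$, we have $\lambda\le C$ and $h_0(s_*)=0$. Hence $|g|\le CT\le\eps$.

On one in $s<-\Lambda$, we have $t_*=0$ and $g(t_*)=0$. By (\ref{fform}) and Lemma \ref{cone}, $\pm f\le-c\lambda^{3/4}$ at $y=\pm b$. Hence $|g|\le b$ for all $t$.

On one in $s>\Lambda$, the same facts give
\[
f\ge c\lambda^{3/4}\quad\text{for }b\le y\le\frac\pi2-b,\qquad f\le-c\lambda^{3/4}\quad\text{at }y=-b\text{ and at }y=\frac\pi2+2m .
\]
We have $0\le g(t_*)\le\pi/4$, and $g(t_*)=\pi/4$ if $t_*<T$. Consequently
\begin{equation}\label{range}
-b\le g\le\pi/4\quad\text{for }t\le t_*,\qquad\pi/4\le g\le\pi/2+2m\quad\text{for }t>t_* .
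\end{equation}

Suppose that (H2) fails at a point $(s,t)$ of a characteristic of the third kind. Since $s<L(t)$, we have $t\le t_*$, and so $g(s,t)>b(s)$. On $[t,t_*]$ we have $\lambda=\jb X$, and $g-b$ increases at a rate at least $cs^{3/4}$. Therefore
\[
h_0(s_*)>0,\qquad t_*-t\le Cs^{-3/4},\qquad|s-s_*|\le Cs^{1/4}.
\]
For large $N$ this contradicts (\ref{gap}).

\step{Step 2. Damping away from $\Sigma$.}
Let $J$ be a time interval on one side of $t_*$. Put $\sigma=1$ if $J$ follows $t_*$, and $\sigma=-1$ if it precedes $t_*$. We claim that along every characteristic
\begin{equation}\label{damp}
\int_J\Big(\sigma f_y(X,t,g)+\frac\lambda{10}\Big)\,dt\le C .
\end{equation}
For the first kind this is clear. For the second kind, $f_y=-2|S|\cos(2g+\vartheta)\le-|S|$.

For the third kind, (\ref{range}) shows that $\sigma f_y=2\sigma|S|\cos(2g-\vartheta)\le-|S|$ unless $\pi/8\le g\le3\pi/8$. In that range $\dot g\ge|S|/2$, so the integral of $|S|$ over the time spent there is at most $\pi/2$. This proves (\ref{damp}).

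Suppose now that $E\ge0$ satisfies
\begin{equation}\label{Eineq}
\sigma\dot E\le\Big(\sigma f_y+\frac\lambda{20}+C\Big)E+C(1+\nu\lambda)\quad\text{on }J,
\end{equation}
and let $E_0$ be its value at the end of $J$ nearer to $t_*$. By (\ref{damp}), the integrating factor between two times is at most $C\exp(-\frac1{20}\int\lambda\,dt)$. Since $T\le\nu$, we obtain
\begin{equation}\label{Ebound}
E\le C(E_0+\nu)\quad\text{on }J .
\end{equation}

\step{Step 3. The first derivative.}
The function $p=g_s$ satisfies
\begin{equation}\label{peq}
\dot p=(f_y-V_s)p+f_s,\qquad p\big|_\Sigma=p_0:=\frac{h_0'-t_0'f}{1-t_0'V},
\end{equation}
and $|p_0|\le C\nu$ by (\ref{nu}). We fix $\eps$ so small that $2C\eps+2m\le1/20$ and $C\eps\le1/2$, where $C$ is the constant in (\ref{coef}). By (\ref{coef}) and (\ref{trans}), $E=|p|/w$ satisfies (\ref{Eineq}). Since $w=1$ on $\Sigma$, we conclude that
\begin{equation}\label{pbound}
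|p|\le C\nu w .
\end{equation}
In particular $|g_t|\le|f|+|Vp|\le\eps^{-1}\jb s$ for large $N$.

\step{Step 4. The H\"older estimate, and (H1).}
For $|s-s'|\le2$ we have $\jb s|t_0(s)-t_0(s')|\le C\nu|s-s'|$. By (H1) and Lemma \ref{strain}(b,c), the restrictions of $V$ and $f(s,t,h_0(s))$ to $\Sigma$ have local $C^{3/4}$ norms at most $C_\eps\jb s$, as functions of $s$. So (\ref{nu}) gives
\begin{equation}\label{p0}
|p_0(s)-p_0(s')|\le C_\eps\nu|s-s'|^{3/4}.
\end{equation}

Take two points $(s_1,t)$ and $(s_2,t)$ with $0<|s_1-s_2|\le1$. By inserting a point of $\Sigma$ between them if necessary, we may assume that they lie on the same closed side of $\Sigma$. Follow their characteristics $X_1$ and $X_2$ toward $\Sigma$, up to the first time $t'$ at which $\rho=|X_1-X_2|$ equals $1$ or one of them meets $\Sigma$.

Write $p_j$ for the value of $p$ along $X_j$, and set
\[
E=\frac{|p_1-p_2|}{w(X_1,\cdot)\,\rho^{3/4}} .
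\]
Between $t'$ and $t$ we have $|\dot\rho|\le C(1+\eps\lambda)\rho$. By (\ref{coef}), (\ref{peq}) and (\ref{pbound}),
\[
\big|\dot p_1-\dot p_2-(f_y-V_s)\big|_{X_1}(p_1-p_2)\big|\le C(1+\nu\lambda)\,w\,\rho^{3/4}.
\]
Hence $E$ satisfies (\ref{Eineq}) along $X_1$.

If $\rho(t')=1$, then $E(t')\le C\nu$ by (\ref{pbound}). Otherwise one characteristic is on $\Sigma$ at time $t'$. By (\ref{nu}) and (\ref{trans}), the other meets $\Sigma$ within a time $C\nu\rho(t')/\jb{s_1}$. During that time its position and its value of $p$ change by at most $C\nu\rho(t')$, because $|V|+|\dot p|\le C\jb{s_1}$. Then (\ref{p0}) gives $E(t')\le C_\eps\nu$.

In both cases (\ref{Ebound}) yields $E(t)\le C_\eps\nu$. Thus $\|p(\cdot,t)\|_{C^{3/4}(I_s)}\le C_\eps\nu w$, and (H1) holds for large $N$.

\step{Step 5. Flatness, and (H3).}
For $s\ge L(t)$, let $g_\pm=g(\pm s,t)$ and $d=\pi/2-g_+-g_-$. Differentiate along the characteristic through $(s,t)$, for which $t\ge t_*$. With $S=S(s,t)$, Lemma \ref{strain}(b), (\ref{fform}) and (\ref{pbound}) give
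\begin{align*}
\dot d&=-f(s,t,g_+)-f(-s,t,g_-)+\big(V(s,t)+V(-s,t)\big)p(-s,t)\\
&=-2|S|\,\sin(g_+-g_--\vartheta)\,\sin d+O\big((1+\nu\lambda)w\big).
\end{align*}
By Step 1, $\sin(g_+-g_--\vartheta)\ge1/2$.

At $t=t_*$ we have $|d|\le\pi/4+2m<1=w$. At a first time when $|d|=w$, we would have $|\sin d|\ge0.8\,w$. Since $\lambda\ge N$, for large $N$ this gives
\[
\frac d{dt}|d|\le-0.08\,\lambda w+C(1+\nu\lambda)w<-2m\lambda w\le\dot w ,
\]
which is impossible. So (H3) holds.

\medskip
We have shown that $\Theta$ maps $\HH$ continuously into itself. By the Schauder--Tychonoff theorem, it has a fixed point $h$.

\subsection{The fixed point is a vortex patch that forms a corner}\label{final}
From here on, constants may depend on all the parameters.

\step{Step 1. The Euler equations.}
By (\ref{equiv}), each curve $t\mapsto Z(X(t),t)$ is a trajectory of the log-Lipschitz field $u(x,t)-u(0,t)$, and so is the origin. The flow of this field therefore maps $\partial\Omega(0)$ onto $\partial\Omega(t)$, and hence $\Omega(0)$ onto $\Omega(t)$. After translation by $x_0(t)=\int_0^tu(0,t')\,dt'$, the domains $\Omega(t)$ form a vortex patch.

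If $\omega(x,t)$ solves (\ref{euler}), so does $\omega(\bar x,T-t)$. The patch of Theorem \ref{thm2} is
\[
\Omega^+(t)=\{\bar x:\ x\in\Omega(T-t)+x_0(T-t)\}.
\]
It remains to examine $\Omega(t)$ at $t=0$ and for $t>0$.

\step{Step 2. The corner.}
At $t=0$ we have $L=\infty$, so $|h|\le2m$ and $|h_s|\le m$ for all $s$. Near the origin, the tangents to the two arcs thus stay within $3m<1/30$ of the coordinate axes. This is (b).

By Lemma \ref{cone} and (\ref{defS}),
\[
|u(x,0)-u(0,0)|\ge\tfrac1{10}|x|\log(1/|x|)\quad\text{for small }x\in\partial\Omega(0).
\]
Every $v\in H^2(\R^2)$ satisfies $|v(x)-v(0)|\le C|x|(\log(1/|x|))^{1/2}$ for small $x$. So on neither side is $u(\cdot,0)$ Lipschitz or of class $H^2$. For $t>0$ the same lemma gives $\|\nabla u(\cdot,t)\|_{L^\infty}\ge L(t)/10$, and $\int_0^TL\,dt=\int_N^\infty\psi_N\,d\tau=\infty$. This is (c).

\step{Step 3. Regularity at the other times.}
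Let $t\ge t_1>0$ and $\phi_1=m\Phi/4$. Then $w(s,t)\le Ce^{-4\phi_1(|s|)}$, so $\int_j^\infty w\,ds\le Ce^{-2\phi_1(j)}$.

By (H1), $h(s,t)$ has limits $h_\pm$ as $s\to\pm\infty$, and $h_++h_-=\pi/2$ by (H3). The unit tangent ${\bf t}=Z_s/|Z_s|$ tends to $e^{-ih_-}$ as $s\to-\infty$ and to $-ie^{ih_+}$ as $s\to+\infty$. These two limits are equal.

Let $\alpha$ be the constant-speed parameter, measured from the origin, so that $|\alpha|\approx e^{-|s|}$. A partition of unity in $|s|$ gives
\[
{\bf t}(\alpha)-{\bf t}(0)=\sum_{j\ge0}{\bf t}_j(\alpha),\qquad\operatorname{supp}{\bf t}_j\subset\{|\alpha|\le Ce^{-j}\},\qquad\|{\bf t}_j(e^{-j}\,\cdot)\|_{C^{3/4}}\le Ce^{-2\phi_1(j)}.
\]
Since $\psi\to0$, we have $\phi_1(\tau)\le\phi_1(j)+(\tau-j)_+/6+C$. By scaling,
\[
\|{\bf t}_j\|_{H^{0.5,\phi_1}}\le Ce^{\phi_1(j)}\big(e^{j/2}\|{\bf t}_j\|_{L^2}+e^{-j/6}\|{\bf t}_j\|_{H^{2/3}}\big)\le Ce^{-\phi_1(j)},
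\]
and likewise $|{\bf t}_j(\alpha)-{\bf t}_j(\beta)|\le Ce^{-\phi_1(j)}\mu_{\phi_1}(|\alpha-\beta|)$.

These bounds are summable in $j$. Together with (\ref{chord}), they show that $\partial\Omega(t)$ is a contour in $H^{1.5,\phi_1}\cap C^{1,\phi_1}$, uniformly for $t\ge t_1$. Lemma \ref{geom} and Proposition \ref{tame}, for the regular weight $\phi_1$, bound $\nabla u$ and $u^\pm$. By (\ref{major}), this proves (a). \qed

\section{Sobolev regularity for a fixed contour}\label{sec5}
For power weights, bounds of the following kind for $u^\pm$ are in \cite{CS,CT,Pr}. We need general weights and a right side that is linear in the highest norm. The proof combines Meyer's telescoping device \cite{Me} with analytic continuation of trigonometric polynomials.

\begin{proposition}\label{tame}
Let $\phi$ and $\phi_0$ be regular weights, and let $z$ be a contour with $1/|z|_*+\|z\|_{C^{1,\phi_0}}\le M$. Then
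\[
\|u\circ z\|_{H^{1.5,\phi}(\Sone)}+\|u^+\|_{H^{2,\phi}(\Omega^+)}+\|u^-\|_{H^{2,\phi}(\Omega^-\cap B(0,R))}\le C\big(1+\|z\|_{H^{1.5,\phi}}\big),
\]
where $C$ depends only on $M$, $R$, $\phi$ and $\phi_0$.
\end{proposition}

\begin{proof}
We may assume $R\ge M+1$. Set $z_j=P_jz$ and $d_j=\|z_{j+1}-z_j\|_{L^2}$, so that
\begin{equation}\label{dj}
\sum_j2^{3j}e^{2\phi(j\log2)}d_j^2\le C\|z\|^2_{H^{1.5,\phi}} .
\end{equation}

\step{Step 1. Analytic approximations.}
For $0\le\sigma\le1$, let $Z=(1-\sigma)z_j+\sigma z_{j+1}$, and write $\dot Z=z_{j+1}-z_j$. For a trigonometric polynomial $P$, let $P^*(w)=\overline{P(\bar w)}$. If $P$ has degree at most $2^{j+1}$, Bernstein's inequality and Taylor's series give
\begin{equation}\label{bern}
\|P(\cdot+iy)-P\|\le\big(e^{2^{j+1}|y|}-1\big)\|P\|
\end{equation}
in every translation-invariant norm. Also $\|z_j'-z'\|_{L^\infty}+2^j\|z_j-z\|_{L^\infty}\to0$, at a rate depending only on $M$ and $\phi_0$.

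We fix first $\delta$ small and then $j_0$ large, and put $y_j=\delta2^{-j}$. Then the following hold for $j\ge j_0$.
\begin{enumerate}
\item[(i)] For $|y|\le y_j$, the functions $Z(\cdot+iy)$ and $Z^*(\cdot+iy)$ are bounded in $C^{1,\phi_0}$, and $|Z(\cdot+iy)|_*\ge1/(2M)$.
\item[(ii)] For $y_j/2\le y\le y_j$ and $x\in\Omega^\pm$, we have $|Z(\beta\mp iy)-x|\ge c\big(2^{-j}+|z(\beta)-x|\big)$.
\end{enumerate}
For (ii), observe that $Z(\beta\mp iy)$ is within $y/(4M)$ of $z(\beta)\mp iyz'(\beta)$. The latter point lies in $\Omega^\mp$, at distance at least $y/(2M)$ from $\Gamma$.

\step{Step 2. The velocity on the contour.}
Define
\[
\TT[Z,g]f(w)=\int_{-\pi}^\pi\frac{f(w+\beta)-f(w)}{Z(w+\beta)-Z(w)}\,g'(w+\beta)\,d\beta .
\]
For $g=Z$ or $g=Z^*$ and $|\im w|\le y_j$, property (i) gives
\[
\frac{g'(w+\beta)}{Z(w+\beta)-Z(w)}=\frac{g'(w)}{Z'(w)}\,\frac1\beta+O\Big(\frac{\mu_{\phi_0}(|\beta|)}{|\beta|}\Big).
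\]
The first term yields a truncated Hilbert transform, and the second is integrable. Hence $\TT[Z,g]$ is uniformly bounded on $L^2$ of each horizontal line of the strip.

The function $G_j=\frac1{4\pi}\TT[z_j,z_j]z_j^*$ is bounded and holomorphic in the strip. By (\ref{BS}), $G_j\to\overline{u\circ z}$ on the real line. Differentiating in $\sigma$ and integrating by parts in $\beta$, we find
\[
G_{j+1}-G_j=\frac1{4\pi}\int_0^1\big(\TT[Z,Z]\dot Z^*-\TT[Z,Z^*]\dot Z\big)\,d\sigma .
\]
By (\ref{bern}), this has $L^2$ norm at most $Cd_j$ on each line $|\im w|\le y_j$. Cauchy's estimates give $\|G_{j+1}-G_j\|_{H^n(\Sone)}\le C_n2^{jn}d_j$ for all $n\ge0$. Lemma \ref{sum}, with $l=0$ and $s=1.5$, and (\ref{dj}) now bound $u\circ z$.

\step{Step 3. The velocity on each side.}
By (\ref{BS}),
\[
\bar u=\frac i2\big(\CC-\bar x{\bf 1}_{\Omega^+}\big),\qquad\CC(x)=\frac1{2\pi i}\oint_\Gamma\frac{\bar y}{y-x}\,dy .
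\]
For $x\in\Omega^\pm$ we set
\[
\CC_j(x)=\frac1{2\pi i}\int_{\im w=\mp y_j}\frac{z_j^*(w)z_j'(w)}{z_j(w)-x}\,dw ,
\]
where the integral is over one period. Then $\CC_j(x)\to\CC(x)$, and by (ii) all derivatives of $\CC_{j_0}$ are bounded.

By (ii) and Cauchy's theorem, $\CC_{j+1}$ may be computed on the same line as $\CC_j$. Since $\partial_\sigma\frac{Z'}{Z-x}=\partial_w\frac{\dot Z}{Z-x}$, we obtain
\[
\CC_{j+1}(x)-\CC_j(x)=\frac1{2\pi i}\int_0^1\!\!\int_{\im w=\mp y_j}\frac{\dot Z^*Z'-(Z^*)'\dot Z}{Z-x}\,dw\,d\sigma .
\]
Put $D=2^{-j}+|z(\beta)-x|$. It follows that
\[
|\partial_x^n(\CC_{j+1}-\CC_j)(x)|\le C_n\int_{\Sone}\rho_j(\beta)D^{-n-1}\,d\beta,\qquad\text{with }\|\rho_j\|_{L^2}\le Cd_j .
\]

For $n\ge1$, the square of this integral is at most $\int D^{-3/2}d\beta\int\rho_j^2D^{-2n-1/2}d\beta$. Moreover
\[
\int_{\Sone}D^{-3/2}\,d\beta\le C2^{j/2},\qquad\int_{\R^2}D^{-2n-1/2}\,dx\le C2^{j(2n-3/2)}.
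\]
For $n=0$, Minkowski's inequality bounds the $L^2(B(0,R))$ norm by $C\sqrt j\,d_j$. Thus
\[
\|\CC_{j+1}-\CC_j\|_{H^n(\Omega^\pm\cap B(0,R))}\le C_n2^{j(n-1/2)}d_j\qquad\text{for }n\ge1 .
\]

These domains are Lipschitz, with constants depending only on $M$, $R$ and $\phi_0$. Stein's extension operator \cite[VI.3]{St} is bounded on every $H^n$ of such a domain. We extend each difference and apply Lemma \ref{sum} with $l=1$, $s=2$ and $a_j=C2^{-j/2}d_j$. With (\ref{dj}), this completes the proof.
\end{proof}

\appendix
\section{Some inequalities for weights}

\begin{lemma}\label{weights}
Let $\phi$ be a regular weight, let $a_0$ be as in Section \ref{sec3}, and let $\mu=\mu_{a\phi}$ with $a_0/2\le a\le a_0$. For every $\delta>0$ there is $C_\delta$ such that, for $r=e^{-\tau}\le1$,
\[
r\int_r^\infty\frac{\mu(\varrho)}{\varrho^2}\,d\varrho\le2\mu(r),\qquad\int_0^{3r}\frac{\mu(\varrho)}\varrho\,d\varrho\le\big(\delta\phi(\tau)+C_\delta\big)\mu(r).
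\]
Moreover, $H^{1.5,\phi}(\Sone)\subset C^{1,a_0\phi/2}(\Sone)$.
\end{lemma}

\begin{proof}
The function $\mu(r)/\sqrt r$ is nonincreasing, which gives the first bound.

For any $B$ we have $\phi'(\tau)\ge B/\sqrt\tau$ when $\tau$ is large. For such $\tau$,
\[
\int_\tau^\infty e^{-a(\phi(\tau')-\phi(\tau))}\,d\tau'\le\int_\tau^\infty e^{-2aB(\sqrt{\tau'}-\sqrt\tau)}\,d\tau'=\frac{\sqrt\tau}{aB}+\frac1{2a^2B^2}.
\]
Since $\sqrt\tau\le\phi(\tau)+C$, the second bound follows by taking $B$ large.

Finally, let $z\in H^{1.5,\phi}$ and $a=a_0/2$. The $j$-th dyadic block of $z'$ is bounded by $Ce^{-\phi(j\log2)}\le Ce^{-\phi(j\log2)/2}\mu(2^{-j})$. Its increment over a distance $r$ is bounded by this quantity times $C\min\{1,2^jr\}$. We have $\mu(2^{-j})\min\{1,2^jr\}\le\mu(r)$ and $\sum_je^{-\phi(j\log2)/2}<\infty$, which proves the embedding.
\end{proof}

\begin{lemma}\label{sum}
Let $\phi$ be a regular weight, $0\le l<s$, and $n>s+\|\phi'\|_{L^\infty}$. If functions $f_j$ on $\Sone$ or $\R^2$ satisfy $2^{-jl}\|f_j\|_{H^l}+2^{-jn}\|f_j\|_{H^n}\le a_j$, then
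\[
\Big\|\sum_{j\ge0}f_j\Big\|^2_{H^{s,\phi}}\le C\sum_{j\ge0}\big(2^{js}e^{\phi(j\log2)}a_j\big)^2 .
\]
\end{lemma}

\begin{proof}
The $k$-th dyadic block of $f_j$ has $L^2$ norm at most $Ca_j\min\{2^{(j-k)l},2^{(j-k)n}\}$. Its $H^{s,\phi}$ norm is therefore at most $C2^{-c|j-k|}2^{js}e^{\phi(j\log2)}a_j$. The claim follows from Young's inequality for sequences.
\end{proof}

\end{document}
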